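\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\modd}{mod}
\DeclareMathOperator{\wide}{wide}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cl}{cl}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\der}{\mathcal{D}^b}

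\begin{document}

\title[Shellability of noncrossing partition posets]{On the shellability of noncrossing partition posets for Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be an arbitrary Coxeter group of finite rank and $c$ a Coxeter element. We prove that the poset $\NC(W,c)$ of noncrossing partitions is EL-shellable. This was known for finite groups, affine groups and groups of rank three. The proof uses perpendicular categories of quiver representations. It also shows that each noncrossing partition is a Coxeter element of the reflection subgroup it determines. As applications, we find the homotopy type of every interval of $\NC(W,c)$, and of the poset of exceptional subcategories of any finite dimensional hereditary algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Noncrossing partitions link Coxeter groups with Artin groups and with representation theory. They underlie the dual presentations of Artin groups~\cite{Be,BrW}. For Weyl groups, they classify the subcategories generated by exceptional sequences of modules over hereditary algebras~\cite{IT,IS,HK}.

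Let $(W,S)$ be a Coxeter system with $S=\{s_1,\dots,s_n\}$, and let $c=s_1\cdots s_n$. Denote by $T$ the set of reflections of $W$ and by $\ell_T$ the word length with respect to $T$. The \emph{absolute order} is defined by $u\leq v$ if $\ell_T(u)+\ell_T(u^{-1}v)=\ell_T(v)$. The \emph{noncrossing partition poset} is
\[
\NC(W,c)=\{w\in W\mid w\leq c\}.
\]
It is graded of rank $n$, and its maximal chains correspond to the factorizations of $c$ into $n$ reflections. In general it is infinite and it is not a lattice.

Our subject is the topology of this poset. Its EL-shellability was proved in type $A$ by Bj\"orner and Edelman~\cite{Bj80}, in type $B$ by Reiner~\cite{Re}, and for all finite Coxeter groups by Athanasiadis, Brady and Watt~\cite{ABW}. Paolini and Salvetti~\cite{PS} proved it for affine groups, as one step in their proof of the $K(\pi,1)$ conjecture for affine Artin groups. Delucchi, Paolini and Salvetti~\cite{DPS} then treated all groups of rank three. The general case is one of the problems in the dual approach to Artin groups surveyed by Paolini~\cite{Pa}.

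\begin{question*}
Is $\NC(W,c)$ EL-shellable for every Coxeter group $W$ and every Coxeter element $c$?
\end{question*}

To the best of our knowledge, even the weaker Cohen--Macaulay property was open in general. We answer the question without any restriction on $W$.

\begin{theorem}\label{t:main-1}
For every Coxeter system $(W,S)$ of finite rank and every Coxeter element $c$, the poset $\NC(W,c)$ is EL-shellable.
\end{theorem}

The labeling is built from simple systems attached to the elements of $\NC(W,c)$. For $w\leq c$, let $W_w$ be the subgroup generated by the reflections $t\leq w$. Like every reflection subgroup, it has a canonical set of Coxeter generators~\cite{Dy90}. Let $\Delta(w)$ be the corresponding set of positive roots.

\begin{theorem}\label{t:main-2}
Let $w\in\NC(W,c)$. Then $\Delta(w)$ has $\ell_T(w)$ elements, and $w$ is the product of the corresponding reflections in a suitable order. Moreover, the Hurwitz action is transitive on the factorizations of $w$ into $\ell_T(w)$ reflections.
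\end{theorem}

This was known for finite groups~\cite{Be}, affine groups~\cite{PS}, groups of rank three~\cite{DPS} and Weyl groups of hereditary algebras~\cite{HK}, and for $w=c$ in all cases~\cite{IS,BDSW}.

Put $w^*=cw^{-1}$. We show that if $v$ covers $u$, then either $\Delta(v)$ is obtained from $\Delta(u)$ by adding a root $\delta$, or this fails and $\Delta(v^*)$ is obtained from $\Delta(u^*)$ by removing a root $\delta$. The label of the cover is $(+,\delta)$ in the first case and $(-,\delta)$ in the second. The labelings in~\cite{ABW,PS,DPS} are different: they assign to a cover the reflection $u^{-1}v$, and depend on a carefully chosen order on $T$. We do not decide whether a labeling of that special form always exists.

The method is adapted from the proof by Fu and Geng~\cite{FG} that cluster-tilting graphs of hereditary categories are connected. They induct on the rank by reduction at an exceptional object $E$. To pass from an exceptional vector bundle $E$ to a smaller object, they use the fact that the projective objects of $E^\perp$ are cogenerated by $E$~\cite[Lemma 5.8]{FG}. We establish the same fact for a sincere exceptional subcategory in place of $E$ (Lemma~\ref{l:cogenerated}). The resulting moves can be made in any order (Proposition~\ref{p:descent}), and this is what strengthens connectedness to shellability. Together with the height of roots, they also give the homotopy type.

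\begin{corollary}\label{c:intro}
Let $n\geq2$. The poset $\NC(W,c)\setminus\{1,c\}$ is homotopy equivalent to a wedge of $(n-2)$-spheres. The spheres are indexed by the elements of $\NC(W,c)$ which lie below no proper subword of $s_1\cdots s_n$.
\end{corollary}

Several other ingredients have earlier sources. To reach non-crystallographic groups we unfold $W$ into the Weyl group of a quiver. This device goes back to Lusztig~\cite{Lu}, see also~\cite{Par}, and Heng~\cite{He} has applied it to quiver representations. The proof of Theorem~\ref{t:main-2} adapts an algorithm of Ringel~\cite{Ri94}. For a single exceptional module, the moves above are those of Schofield induction~\cite{Ri98}. For finite $W$, the relations $\sqsubset$ and $\ll$ of Section~\ref{s:reduction}, and their behaviour under complements, were studied by Biane and Josuat-Verg\`es~\cite{BJ}. The two kinds of covers are closely related to the relatively injective and relatively projective terms of exceptional sequences~\cite{ISen}.

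Section~\ref{s:recollection} collects the background. In Section~\ref{s:unfolding} we attach a category of quiver representations to each noncrossing partition, and in Section~\ref{s:simple} we prove Theorem~\ref{t:main-2}. Section~\ref{s:reduction} treats the reduction to perpendicular categories. Theorem~\ref{t:main-1} is proved in Section~\ref{s:proof}, and Section~\ref{s:consequences} contains the applications.

\subsection*{Conventions}
We fix $(W,S)$ and $c$, and write $\NC=\NC(W,c)$. We write $u\lessdot v$ if $v$ covers $u$. The field $k$ is algebraically closed. Modules are finite dimensional, and subcategories are full and closed under isomorphisms. The dimension vector of a module $X$ is denoted by $[X]$.

\section{Recollection on noncrossing partitions and exceptional sequences}\label{s:recollection}

\subsection{Roots and Hurwitz moves}
Let $(m_{ij})$ be the Coxeter matrix. For $i\neq j$ put $a_{ij}=2\cos(\pi/m_{ij})$, with $a_{ij}=2$ if $m_{ij}=\infty$. On the real vector space $V$ with basis $\alpha_1,\dots,\alpha_n$, define bilinear forms by
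\[
\langle\alpha_i,\alpha_j\rangle=\begin{cases}1&i=j,\\-a_{ij}&i<j,\\0&i>j,\end{cases}
\qquad (x|y)=\langle x,y\rangle+\langle y,x\rangle .
\]
Let $\Phi^+\subset V$ be the set of positive roots in the geometric representation of $W$. The reflections are the maps $s_\beta(x)=x-(\beta|x)\beta$ with $\beta\in\Phi^+$. For a root $\beta$, let $|\beta|$ be the positive one of $\pm\beta$. The \emph{height} $\hgt x$ is the sum of the coordinates of $x\in V$.

We have $\ell_T(c)=n$ by~\cite{Dy01}. A \emph{$c$-sequence for} $w\in\NC$ is a sequence $(\beta_1,\dots,\beta_r)$ of positive roots with $w=s_{\beta_1}\cdots s_{\beta_r}$ and $r=\ell_T(w)$. Its terms are called \emph{$c$-roots}. A \emph{Hurwitz move} replaces two adjacent terms $(\beta,\gamma)$ by $(|s_\beta\gamma|,\beta)$ or by $(\gamma,|s_\gamma\beta|)$. It preserves the product of the reflections and the subgroup they generate. If $(\beta|\gamma)=0$, it just swaps the two terms.

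Hurwitz moves show that a subsequence of a $c$-sequence for $w$ is a $c$-sequence for an element $\leq w$. If $u\leq v\leq c$, then $vu^{-1}\leq v$, and concatenating $c$-sequences for $vu^{-1}$ and for $u$ gives one for $v$. In particular, this applies to $c=w^*w$.

\begin{lemma}\label{l:height}
Let $\beta\neq\gamma$ be positive roots with $(\beta|\gamma)>0$ and $\hgt\beta\leq\hgt\gamma$. Then $\hgt|s_\beta\gamma|<\hgt\gamma$.
\end{lemma}
\begin{proof}
Put $a=(\beta|\gamma)$. If the assertion fails, then $a\hgt\beta\geq2\hgt\gamma$, so $a\geq2$. Define $x_j$ for $j\in\Z$ by $x_0=\beta$, $x_1=\gamma$ and $x_{j-1}+x_{j+1}=ax_j$. By induction, $(x_j|x_{j+1})=a$ and $x_{j\pm1}=-s_{x_j}x_{j\mp1}$, so all $x_j$ are roots. They are pairwise distinct since $a\geq2$.

We have $\hgt x_{-1}\geq\hgt x_1\geq\hgt x_0>0$. As $a\geq 2$, the heights continue to increase weakly in both directions, so all $x_j$ are positive. But $s_\beta x_j=-x_{-j}$ for all $j$, because this holds for $j=0,1$. This is impossible, since an element of $W$ makes only finitely many positive roots negative.
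\end{proof}

\subsection{Lexicographic shellability}
Let $P$ be a bounded graded poset of finite rank, and let $\lambda$ map the covers of $P$ to a totally ordered set. Read the labels of a maximal chain of an interval from bottom to top. The map $\lambda$ is an \emph{EL-labeling} if each interval has exactly one maximal chain with weakly increasing labels, and this chain lexicographically precedes all the others. If such a map exists, then $P$ is \emph{EL-shellable}.

Assume in addition that the labels are well ordered, and that distinct covers of an element have distinct labels. Then the lexicographic order well-orders the maximal chains of each interval $[u,v]$, and it is a shelling of the order complex of the open interval $(u,v)$. If $[u,v]$ has rank $r\geq2$, this complex is homotopy equivalent to a wedge of $(r-2)$-spheres, one for each maximal chain with strictly decreasing labels. See~\cite{Bj80,BjW}, and~\cite{Bj84} for shellings of infinite complexes.

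\subsection{Exceptional subcategories}
Let $Q$ be a finite acyclic quiver, and let $\chi$ be the Euler form of $\modd kQ$. A subcategory is \emph{wide} if it is closed under kernels, cokernels and extensions. Write $\wide(\mathcal{X})$ for the smallest wide subcategory containing $\mathcal{X}$. The subcategories
\begin{align*}
\mathcal{X}^\perp&=\{Y\mid\Hom(\mathcal{X},Y)=0=\Ext^1(\mathcal{X},Y)\},\\
{}^\perp\mathcal{X}&=\{Y\mid\Hom(Y,\mathcal{X})=0=\Ext^1(Y,\mathcal{X})\}
\end{align*}
are wide. A module $E$ is \emph{exceptional} if it is indecomposable and $\Ext^1(E,E)=0$. A sequence $(E_1,\dots,E_r)$ of such modules is \emph{exceptional} if $E_i\in E_j^\perp$ for $i<j$. We then call $\wide(E_1,\dots,E_r)$ an \emph{exceptional subcategory}.

Number the vertices of $Q$ so that arrows go from smaller to larger vertices. Let $c_Q$ be the product of the simple reflections of the Weyl group $W_Q$ in this order. In the next proposition, (1) and (2) can be found in~\cite{CB,GL,HK}, (3) is from~\cite{Ri76}, (4) is~\cite[Theorems 1.4 and 4.1]{IS}, and (5) follows from~\cite{Bo} since $kQ$ is hereditary.

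\begin{proposition}\label{p:facts}
Let $(E_1,\dots,E_r)$ be an exceptional sequence and $\mm=\wide(E_1,\dots,E_r)$.
\begin{itemize}
\item[(1)] Exceptional modules are determined by their dimension vectors, and the vectors $[E_i]$ are linearly independent.
\item[(2)] The category $\mm$ is equivalent to the module category of an acyclic quiver with $r$ vertices, and $\mm=\modd kQ$ if $r=|Q_0|$. If $\mathcal{X}=\wide(E_1,\dots,E_j)$ and $\mathcal{Y}=\wide(E_{j+1},\dots,E_r)$, then $\mathcal{X}=\mm\cap\mathcal{Y}^\perp$ and $\mathcal{Y}=\mm\cap{}^\perp\mathcal{X}$.
\item[(3)] If $\Hom(E_i,E_j)=0$ for all $i\neq j$, then the $E_i$ are the simple objects of $\mm$.
\item[(4)] If $x_1,\dots,x_{|Q_0|}$ are positive real roots of $Q$ with $s_{x_1}\cdots s_{x_{|Q_0|}}=c_Q$, then they are the dimension vectors of an exceptional sequence.
\item[(5)] Each $M\in\der(kQ)$ lies in a triangle $M'\to M\to LM\to M'[1]$ such that the cohomology of $M'$ is in $\mm$ and that of $LM$ is in $\mm^\perp$. Here $L$ is a triangle functor which vanishes on $\mm$, and $\Hom(LM,Y)\cong\Hom(M,Y)$ naturally for $Y\in\mm^\perp$.
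\end{itemize}
\end{proposition}

We often use the following consequence of $\Ext^2=0$. If $\Ext^1(X,Y)=0$, then $\Ext^1(X',Y')=0$ for each submodule $X'$ of $X$ and each quotient $Y'$ of $Y$.

\section{Unfolding of Coxeter groups}\label{s:unfolding}

\subsection{The quiver}
Let $\mathfrak{M}$ be the set of integers $m\geq3$ which occur among the $m_{ij}$. Put
\[
\Xi=\prod_{m\in\mathfrak{M}}\{1,\dots,m-1\},\qquad \nu=|\Xi|,\qquad d_\xi=\prod_{m\in\mathfrak{M}}\sin\frac{\pi\xi_m}{m}>0\quad(\xi\in\Xi).
\]
For $m\in\mathfrak{M}$, define a $\Xi\times\Xi$ matrix $N_m$ as follows. Its $(\xi,\eta)$-entry is $1$ if $|\xi_m-\eta_m|=1$ and all other coordinates of $\xi$ and $\eta$ agree, and is $0$ otherwise. Put $N_2=0$ and $N_\infty=2I$. These matrices are symmetric, and $N_{m_{ij}}d=a_{ij}d$ for $i\neq j$.

From now on, $Q$ is the quiver with vertex set $\{1,\dots,n\}\times\Xi$ which has $N_{m_{ij}}(\xi,\eta)$ arrows $(i,\xi)\to(j,\eta)$ for $i<j$. Let $e_{i,\xi}$ be its simple roots. Let $\widehat{s}_i\in W_Q$ be the product of the commuting simple reflections at the vertices $(i,\xi)$, $\xi\in\Xi$.

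If $m=m_{ij}$ is finite, the full subquiver on $\{i,j\}\times\Xi$ is a disjoint union of Dynkin quivers of type $A_{m-1}$. The element $\widehat{s}_i\widehat{s}_j$ is a Coxeter element of this subquiver, so it has order $m$. Hence we obtain a homomorphism $W\to W_Q$, $w\mapsto\widehat{w}$, with $\widehat{c}=c_Q$.

Define linear maps $\varphi\colon\R^{Q_0}\to V$ and $\psi\colon V\to\R^{Q_0}$ by
\[
\varphi(e_{i,\xi})=d_\xi\alpha_i,\qquad\psi(\alpha_i)=\sum_{\xi\in\Xi}d_\xi e_{i,\xi}.
\]
The equations $N_{m_{ij}}d=a_{ij}d$ give, for $x\in\R^{Q_0}$, $y\in V$ and $w\in W$,
\begin{equation}\label{e:equivariant}
\begin{aligned}
\varphi(\widehat{w}x)&=w\varphi(x), &\qquad \widehat{w}\psi(y)&=\psi(wy),\\
\chi(x,\psi y)&=\langle\varphi x,y\rangle, &\qquad \chi(\psi y,x)&=\langle y,\varphi x\rangle .
\end{aligned}
\end{equation}

\subsection{Blocks}
For $\beta\in\Phi^+$, let $B(\beta)$ be the set of positive real roots $x$ of $Q$ with $\widehat{s}_\beta x=-x$.

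\begin{lemma}\label{l:block}
The set $B(\beta)$ has $\nu$ elements. The corresponding reflections commute and have product $\widehat{s}_\beta$. There are numbers $d(x)$, $x\in B(\beta)$, forming a rearrangement of the $d_\xi$, such that
\[
\varphi(x)=d(x)\beta\qquad\text{and}\qquad\psi(\beta)=\sum_{x\in B(\beta)}d(x)x .
\]
\end{lemma}
\begin{proof}
A vector negated by $\widehat{s}_i$ is supported on $\{i\}\times\Xi$, and there are no arrows between these vertices. So the real roots negated by $\widehat{s}_i$ are the $\pm e_{i,\xi}$. Write $\beta=w\alpha_i$. Then the real roots negated by $\widehat{s}_\beta$ are the $\pm\widehat{w}e_{i,\xi}$. Since $\varphi(\widehat{w}e_{i,\xi})=d_\xi\beta$, the root $\widehat{w}e_{i,\xi}$ is positive. Thus $B(\beta)=\{\widehat{w}e_{i,\xi}\mid\xi\in\Xi\}$, and the assertions follow from \eqref{e:equivariant}.
\end{proof}

In particular, the sets $B(\beta)$ are pairwise disjoint. Also, only finitely many positive roots have height below a given bound, because this bounds the coordinates of the elements of $B(\beta)$.

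\subsection{The category associated with a noncrossing partition}
Take a $c$-sequence for $c$, and replace each term $\beta$ by the elements of $B(\beta)$ in any order. We get a factorization of $c_Q$ into $n\nu=|Q_0|$ reflections, hence an exceptional sequence by Proposition~\ref{p:facts}(4).

So for each $c$-root $\beta$ there is a set $\mb(\beta)$ of $\nu$ exceptional modules with dimension vectors $B(\beta)$. We call it the \emph{block} of $\beta$. Since the order inside $B(\beta)$ was arbitrary, there are no morphisms or extensions between distinct members of a block. Let $E_\beta$ be their direct sum, and write $d(X)=d([X])$.

For $c$-roots $\beta,\gamma$ and modules $X\in\mb(\beta)$, $Y\in\mb(\gamma)$, Lemma~\ref{l:block} and \eqref{e:equivariant} give
\begin{equation}\label{e:sum}
\begin{aligned}
\sum_{Y'\in\mb(\gamma)}\chi(X,Y')\,d(Y')&=d(X)\langle\beta,\gamma\rangle,\\
\sum_{X'\in\mb(\beta)}d(X')\,\chi(X',Y)&=d(Y)\langle\beta,\gamma\rangle .
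\end{aligned}
\end{equation}

Every $c$-sequence $(\beta_1,\dots,\beta_r)$ for an element $w$ extends to one for $c$. Hence its blocks form an exceptional sequence, and $\langle\beta_j,\beta_i\rangle=0$ for $i<j$ by \eqref{e:sum}. Put
\[
\ma(w)=\wide(E_{\beta_1},\dots,E_{\beta_r}).
\]

\begin{lemma}\label{l:category}
The category $\ma(w)$ depends only on $w$. If $u\leq v\leq c$ and $x=vu^{-1}$, then
\[
\ma(x)=\ma(v)\cap\ma(u)^\perp\qquad\text{and}\qquad\ma(u)=\ma(v)\cap{}^\perp\ma(x).
\]
In particular, $\ma(u)\subseteq\ma(v)$ and $\ma(u^*)=\ma(u)^\perp$.
\end{lemma}
\begin{proof}
Fix a $c$-sequence for $w^*$. By Proposition~\ref{p:facts}(2), the category $\ma(w)$ is the left perpendicular category of its blocks, whichever $c$-sequence for $w$ is used. For the formulas, apply the same proposition to the concatenation of $c$-sequences for $x$ and $u$.
\end{proof}

\section{Simple systems of noncrossing partitions}\label{s:simple}

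\begin{lemma}\label{l:pair}
Let $(\beta,\gamma)$ be a $c$-sequence with $\Hom(E_\beta,E_\gamma)\neq0$. Then $(\beta|\gamma)>0$. Moreover, $E_\beta$ is a submodule of a power of $E_\gamma$, or $E_\gamma$ is a quotient of a power of $E_\beta$.
\end{lemma}
\begin{proof}
Put $a=(\beta|\gamma)=\langle\beta,\gamma\rangle$. For $Y\in\mb(\gamma)$, let $C_Y$ be the cone of the evaluation morphism
\[
\bigoplus_{X\in\mb(\beta)}\RHom(X,Y)\otimes X\longrightarrow Y .
\]
This is the left mutation of $Y$ through the block of $\beta$, so it is an exceptional object of $\der(kQ)$. Being indecomposable, it has cohomology in a single degree.

Let $e_Y\colon\bigoplus_X\Hom(X,Y)\otimes X\to Y$ be the evaluation map of modules. Then $\HH^{-1}(C_Y)=\ker e_Y$, the module $\HH^0(C_Y)$ contains $\coker e_Y$, and $C_Y$ has no other cohomology. By \eqref{e:sum}, the image under $\varphi$ of the class of $C_Y$ is
\[
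d(Y)(\gamma-a\beta)=d(Y)\,s_\beta\gamma .
\]
So the sign of the root $s_\beta\gamma$ determines the degree of $C_Y$, simultaneously for all $Y$.

If $s_\beta\gamma$ is negative, then $a>0$ and every $e_Y$ is surjective. Thus $E_\gamma$ is a quotient of a power of $E_\beta$.

If $s_\beta\gamma$ is positive, then every $e_Y$ is injective. Hence each $X\in\mb(\beta)$ with $\Hom(X,E_\gamma)\neq0$ embeds in $E_\gamma$, and so satisfies $\Ext^1(X,E_\gamma)=0$. There is at least one such $X$, and for it \eqref{e:sum} gives $a>0$. Now \eqref{e:sum} shows that $\Hom(X,E_\gamma)\neq0$ for every $X\in\mb(\beta)$. Thus $E_\beta$ embeds in a power of $E_\gamma$.
\end{proof}

\begin{proposition}\label{p:simple}
Every $c$-sequence for $w$ is Hurwitz equivalent to a $c$-sequence whose blocks consist of the simple objects of $\ma(w)$.
\end{proposition}
\begin{proof}
In the given Hurwitz orbit, choose $(\beta_1,\dots,\beta_r)$ with minimal sum of heights. This is possible since there are finitely many positive roots of bounded height. Write $E_i=E_{\beta_i}$. By Proposition~\ref{p:facts}(3), it is enough to show that $\Hom(E_i,E_j)=0$ for $i<j$.

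Suppose not, and choose $i<j$ with $\Hom(E_i,E_j)\neq0$ and $j-i$ minimal. For $i<l<j$ we then have $\Hom(E_i,E_l)=0=\Hom(E_l,E_j)$. We apply Lemma~\ref{l:pair}.

If $E_i$ embeds in a power of $E_j$, then $\Ext^1(E_j,E_l)=0$ implies $\Ext^1(E_i,E_l)=0$. By \eqref{e:sum}, $(\beta_i|\beta_l)=0$ for all $i<l<j$. If $E_j$ is a quotient of a power of $E_i$, then $\Ext^1(E_l,E_i)=0$ implies $\Ext^1(E_l,E_j)=0$. So $(\beta_l|\beta_j)=0$ for all $i<l<j$.

In both cases, swaps of orthogonal roots make $\beta_i$ and $\beta_j$ adjacent. Since $(\beta_i|\beta_j)>0$, Lemma~\ref{l:height} provides a Hurwitz move which lowers the sum of heights. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main-2}]
Let $(\delta_1,\dots,\delta_r)$ be a $c$-sequence for $w$ as in Proposition~\ref{p:simple}. The set $\{\delta_1,\dots,\delta_r\}$ is determined by the simple objects of $\ma(w)$, hence by $w$.

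Consider two orderings of this set which are both $c$-sequences. If $\delta$ and $\delta'$ occur in opposite orders in them, then $\langle\delta,\delta'\rangle=0=\langle\delta',\delta\rangle$. So the two orderings are related by swaps of adjacent orthogonal roots. With Proposition~\ref{p:simple}, this proves that the Hurwitz action is transitive. Each reflection $t\leq w$ occurs in some $c$-sequence for $w$, so the $s_{\delta_i}$ generate $W_w$.

Fix $i<j$ and put $a=-(\delta_i|\delta_j)$. Let $M$ be the matrix with entries $\dim\Ext^1(X,Y)$, where $X\in\mb(\delta_i)$ and $Y\in\mb(\delta_j)$. By \eqref{e:sum}, we have $a\geq0$, and $M^{\mathsf{T}}M$ has a positive eigenvector with eigenvalue $a^2$. Hence $a$ is the norm of $M$. By Kronecker's theorem, the norm of an integer matrix is at least $2$ or equals $2\cos(\pi/m)$ for an integer $m\geq2$~\cite[Chapter 1]{GHJ}. A set of positive roots whose pairwise products are the negatives of such numbers is the canonical simple system of the subgroup it generates~\cite[Theorem 4.4]{Dy90}. Therefore $\Delta(w)=\{\delta_1,\dots,\delta_r\}$.
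\end{proof}

We record two facts from this proof. The simple objects of $\ma(w)$ are the members of the blocks $\mb(\delta)$ with $\delta\in\Delta(w)$. Moreover, \emph{an element $w\in\NC$ is determined by $\Delta(w)$}.

For $J\subseteq\Delta(w)$, let $w_J\leq w$ be the product of the $s_{\delta_i}$ with $\delta_i\in J$, taken in the order above. By Proposition~\ref{p:facts}(3), we have $\Delta(w_J)=J$. The category $\ma(w_J)$ is the Serre subcategory of $\ma(w)$ generated by the blocks of $J$. We abbreviate $w^\delta=w_{\Delta(w)\setminus\{\delta\}}$.

\section{Reduction to perpendicular categories}\label{s:reduction}

\subsection{Supports}

\begin{lemma}\label{l:coefficients}
Let $v\in\NC$, and let $\beta$ be a $c$-root with $s_\beta\leq v$. Then
\[
\beta=\sum_{\delta\in\Delta(v)}b_\delta\,\delta,\qquad b_\delta\in\{0\}\cup[1,\infty).
\]
If $b_\delta=0$, then no member of $\mb(\delta)$ is a composition factor of $E_\beta$ in $\ma(v)$. If $b_\delta>0$, then every member is.
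\end{lemma}
\begin{proof}
For $X\in\mb(\beta)$, we have $[X]=\sum_Y[X:Y]\,[Y]$, where $Y$ runs over the simple objects of $\ma(v)$ and $[X:Y]$ is the multiplicity. Applying $\varphi$ gives $\beta=\sum b_\delta\delta$ with $b_\delta\geq0$. Apply $\psi$ to this equation and compare the coefficients of the linearly independent vectors $[Y]$. We obtain
\[
\sum_{X\in\mb(\beta)}d(X)\,[X:Y]=b_\delta\,d(Y)\qquad\text{for all }Y\in\mb(\delta).
\]
This proves the assertion on composition factors. If $b_\delta>0$, choose $Y\in\mb(\delta)$ with $d(Y)=\min_\xi d_\xi$. The left hand side is then at least $d(Y)$, so $b_\delta\geq1$.
\end{proof}

Let $u\leq v$ in $\NC$. By Lemma~\ref{l:coefficients}, the smallest Serre subcategory of $\ma(v)$ containing $\ma(u)$ is $\ma(v_J)$ for a unique $J\subseteq\Delta(v)$. Put $\cl_v(u)=v_J$.

\begin{definition}
Let $u\leq v$ in $\NC$. We write $u\sqsubset v$ if $\Delta(u)\subseteq\Delta(v)$, that is, if $\cl_v(u)=u$. We write $u\ll v$ if $\cl_v(u)=v$. Both relations allow $u=v$.
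\end{definition}

Thus $u\ll v$ means that $\ma(u)$ is \emph{sincere} in $\ma(v)$: each simple object of $\ma(v)$ is a composition factor of an object of $\ma(u)$.

For $w\in\NC$ and $\delta\in\Delta(w)$, we have $w^\delta\lessdot w$. So there are $c$-roots $p(w,\delta)$ and $q(w,\delta)$ with
\[
w=w^\delta s_{p(w,\delta)}=s_{q(w,\delta)}w^\delta .
\]

\begin{lemma}\label{l:projective}
The block of $p(w,\delta)$ consists of the projective covers in $\ma(w)$ of the members of $\mb(\delta)$. The block of $q(w,\delta)$ consists of their injective hulls.
\end{lemma}
\begin{proof}
Put $p=p(w,\delta)$. The category $\ma(s_p)$ is semisimple, and its indecomposable objects are the $\nu$ members of $\mb(p)$. By Lemma~\ref{l:category} it equals $\ma(w)\cap{}^\perp\ma(w^\delta)$, so it contains the $\nu$ projective covers. The second assertion is dual.
\end{proof}

Blocks are disjoint. Hence a $c$-root whose block contains a projective object of $\ma(w)$ equals $p(w,\delta)$ for some $\delta$. The same holds for injective objects and $q(w,\delta)$.

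\begin{lemma}\label{l:closure}
Let $u\leq z\leq v$ in $\NC$.
\begin{itemize}
\item[(1)] We have $u\leq\cl_v(u)$, and moreover $u\ll\cl_v(u)$.
\item[(2)] If $u\ll z$, then $\cl_v(z)=\cl_v(u)$. In particular, $\ll$ is transitive.
\item[(3)] If $u\ll v$, then $z\ll v$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) We use induction on $\ell_T(v)$. Let $\cl_v(u)=v_J$. If $J=\Delta(v)$, there is nothing to prove. Otherwise, choose $\delta\in\Delta(v)\setminus J$, and put $q=q(v,\delta)$ and $x=vu^{-1}$.

No member of $\mb(\delta)$ is a composition factor of an object of $\ma(u)$. So their injective hulls in $\ma(v)$ lie in $\ma(v)\cap\ma(u)^\perp=\ma(x)$, and they are injective there. Hence $q=q(x,\varepsilon)$ for some $\varepsilon\in\Delta(x)$. It follows that
\[
v^\delta=s_qv=s_qxu=x^\varepsilon u,\qquad\ell_T(x^\varepsilon)+\ell_T(u)=\ell_T(v^\delta).
\]
Thus $u\leq v^\delta$. Since $\ma(v^\delta)$ is a Serre subcategory of $\ma(v)$, we have $\cl_{v^\delta}(u)=\cl_v(u)$. Now apply the induction hypothesis.

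(2) A Serre subcategory of $\ma(v)$ containing $\ma(u)$ meets $\ma(z)$ in a Serre subcategory of $\ma(z)$ containing $\ma(u)$. So it contains $\ma(z)$.

(3) This is clear from $\ma(u)\subseteq\ma(z)$.
\end{proof}

\subsection{Projective objects of perpendicular categories}
The next lemma is the counterpart of~\cite[Lemma 5.8]{FG}.

\begin{lemma}\label{l:cogenerated}
Let $\cu\subseteq\mm$ be exceptional subcategories of $\modd kQ$ such that $\cu$ is sincere in $\mm$. Then each projective object of $\mm\cap\cu^\perp$ is a submodule of an object of $\cu$. Consequently, it is projective in the whole perpendicular category $\cu^\perp\subseteq\modd kQ$.
\end{lemma}
\begin{proof}
The last assertion follows from the first, since $\Ext^1(\cu,\cu^\perp)=0$. To prove the first, identify $\mm$ with $\modd\Lambda$ for a hereditary algebra $\Lambda$, and form perpendicular categories in $\modd\Lambda$.

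Let $U$ be a projective generator of $\cu$. It is a sincere $\Lambda$-module with $\Ext^1(U,U)=0$. Let $f\colon\Lambda\to U^a$ be given by a basis of $\Hom(\Lambda,U)$, and let $K=\ker f$. As $\Lambda/K$ embeds in $U^a$, we have $\Ext^1(\Lambda/K,U)=0$. So each map $K\to U$ extends to $\Lambda$, hence factors through $f$, hence is zero. Since $K$ is projective and $U$ is sincere, $K=0$. We obtain an exact sequence
\[
0\to\Lambda\to U^a\to C\to0 .
\]

Consider the triangles $M'\to M\to LM\to M'[1]$ of Proposition~\ref{p:facts}(5) for the subcategory $\cu$. Let $M$ be a module. For $j\neq-1,0$, the module $\HH^j(LM)\cong\HH^{j+1}(M')$ lies in $\cu\cap\cu^\perp=0$. Furthermore, $\HH^{-1}(LM)$ embeds in $\HH^0(M')\in\cu$.

Since $L(U^a)=0$, we have $LC\cong L\Lambda[1]$. Both $LC$ and $L\Lambda$ are concentrated in degrees $-1$ and $0$. Hence $L\Lambda$ is a module $P\cong\HH^{-1}(LC)$, and $P$ embeds in an object of $\cu$. Finally, the functor $\Hom(P,-)\cong\Hom(\Lambda,-)$ is exact and faithful on $\cu^\perp$. So $P$ is a projective generator of $\cu^\perp$, and the lemma follows.
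\end{proof}

\begin{proposition}\label{p:descent}
Let $u\ll v$ in $\NC$.
\begin{itemize}
\item[(1)] We have $\Delta(v^*)\subseteq\Delta(u^*)$.
\item[(2)] For each $\delta\in\Delta(u^*)\setminus\Delta(v^*)$, there is $z\in\NC$ with
\[
u\lessdot z,\qquad u\ll z\ll v,\qquad\Delta(z^*)=\Delta(u^*)\setminus\{\delta\}.
\]
\end{itemize}
\end{proposition}
\begin{proof}
Put $x=vu^{-1}$, so that $u^*=v^*x$ and $\ma(x)=\ma(v)\cap\ma(u)^\perp$. By Lemma~\ref{l:cogenerated}, the projective objects of $\ma(x)$ are projective in $\ma(u^*)=\ma(u)^\perp$. By Lemma~\ref{l:projective}, there is a subset $D\subseteq\Delta(u^*)$ such that
\[
\{p(x,\varepsilon)\mid\varepsilon\in\Delta(x)\}=\{p(u^*,\delta)\mid\delta\in D\}.
\]

The category $\ma(x)$ is generated as a wide subcategory by its projective objects. Hence $\ma(v^*)=\ma(u^*)\cap\ma(x)^\perp$ consists of the objects of $\ma(u^*)$ having no composition factor in $\mb(\delta)$ for any $\delta\in D$. Therefore $\Delta(v^*)=\Delta(u^*)\setminus D$, which proves (1).

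Let $\delta\in D$, and write $p=p(u^*,\delta)=p(x,\varepsilon)$. Put $z=s_pu$. The factorization $v=x^\varepsilon s_pu$ is additive for $\ell_T$, so $u\lessdot z\leq v$. Also $z^*=u^*s_p=(u^*)^\delta$, which gives the formula for $\Delta(z^*)$.

The category $\ma(z)$ is generated by $\ma(u)$ and $E_p$. By Lemma~\ref{l:cogenerated}, $E_p$ is a submodule of an object of $\ma(u)$. Hence $u\ll z$. Finally, $z\ll v$ by Lemma~\ref{l:closure}(3).
\end{proof}

\section{Proof of Theorem~\ref{t:main-1}}\label{s:proof}

Fix a total order $\prec$ on $\Phi^+$ such that $\hgt\beta<\hgt\gamma$ implies $\beta\prec\gamma$. It is a well-order, since there are finitely many positive roots of bounded height. We order the set $\{-,+\}\times\Phi^+$ lexicographically, with $-$ before $+$.

Let $u\lessdot v$. By Lemma~\ref{l:closure}(1), the element $\cl_v(u)$ equals $u$ or $v$. So exactly one of $u\sqsubset v$ and $u\ll v$ holds. In view of Proposition~\ref{p:descent}(1), we may define
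\[
\lambda(u,v)=\begin{cases}
(+,\delta)&\text{if $u\sqsubset v$ and $\Delta(v)\setminus\Delta(u)=\{\delta\}$},\\
(-,\delta)&\text{if $u\ll v$ and $\Delta(u^*)\setminus\Delta(v^*)=\{\delta\}$}.
\end{cases}
\]
An element $v$ is determined by $\Delta(v)$, and also by $\Delta(v^*)$. Hence distinct covers of $u$ have distinct labels.

We show that $\lambda$ is an EL-labeling. Fix $u<v$ in $\NC$, and put
\[
\bar u=\cl_v(u),\qquad D=\Delta(u^*)\setminus\Delta(\bar u^*),\qquad F=\Delta(v)\setminus\Delta(\bar u).
\]
Then $u\ll\bar u\sqsubset v$ and $|D|=\ell_T(\bar u)-\ell_T(u)$.

\medskip
\noindent\textbf{Step 1: there is an increasing chain.}
If $D\neq\emptyset$, apply Proposition~\ref{p:descent}(2) to $u\ll\bar u$ and the smallest $\delta\in D$. This gives a cover $u\lessdot z$ with label $(-,\delta)$ such that $z\ll\bar u$ and $\Delta(z^*)\setminus\Delta(\bar u^*)=D\setminus\{\delta\}$. By induction on $|D|$, there is a maximal chain from $u$ to $\bar u$ whose labels are the $(-,\delta)$ with $\delta\in D$, in increasing order.

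Continue from $\bar u$ to $v$ through elements $v_J$, adding the roots of $F$ to $J$ in increasing order. The new labels are the $(+,\delta)$ with $\delta\in F$. We obtain a maximal chain of $[u,v]$ with strictly increasing labels.

\medskip
\noindent\textbf{Step 2: it is the only weakly increasing chain.}
In a weakly increasing maximal chain, the labels with sign $-$ come first. So the chain has the form
\[
u=z_0\ll z_1\ll\dots\ll z_j\sqsubset z_{j+1}\sqsubset\dots\sqsubset z_r=v .
\]
By Lemma~\ref{l:closure}(2), we have $\bar u=\cl_v(z_j)=z_j$.

For $i\leq j$, the sets $\Delta(z_i^*)$ decrease from $\Delta(u^*)$ to $\Delta(\bar u^*)$ by one root at a time. For $i\geq j$, the sets $\Delta(z_i)$ increase from $\Delta(\bar u)$ to $\Delta(v)$ by one root at a time. Hence the labels are those of Step~1, and they occur in the same order. Since distinct covers of an element have distinct labels, the two chains coincide.

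\medskip
\noindent\textbf{Step 3: it is lexicographically first.}
Let $\lambda_0$ be the first label of the increasing chain. We claim that $\lambda(u,z)\geq\lambda_0$ whenever $u\lessdot z\leq v$.

Suppose first that $u\ll z$, with label $(-,\delta)$. By Lemma~\ref{l:closure}, $z\ll\cl_v(z)=\bar u$. So $\Delta(\bar u^*)\subseteq\Delta(z^*)$ by Proposition~\ref{p:descent}(1), and hence $\delta\in D$. Therefore $\lambda_0=(-,\min D)\leq\lambda(u,z)$.

Suppose next that $u\sqsubset z$, with label $(+,\beta)$. If $D\neq\emptyset$, then $\lambda_0$ has sign $-$ and we are done. Otherwise $\bar u=u$ and $\lambda_0=(+,\min F)$. Write $\beta=\sum_{\delta\in\Delta(v)}b_\delta\delta$ as in Lemma~\ref{l:coefficients}.

The members of $\mb(\beta)$ are simple objects of $\ma(z)$ which do not lie in its Serre subcategory $\ma(u)$. Since $\ma(u)$ is also a Serre subcategory of $\ma(v)$, we must have $b_\delta>0$ for some $\delta\in\Delta(v)\setminus\Delta(u)=F$. Then $b_\delta\geq1$, so either $\beta=\delta$ or $\hgt\beta>\hgt\delta$. In both cases $\beta\succeq\delta\succeq\min F$. This proves the claim.

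Now take any other maximal chain of $[u,v]$, and let $y$ be the element at which it first leaves the increasing chain. The part of the increasing chain above $y$ is the increasing chain of $[y,v]$. By the claim for $[y,v]$, and since distinct covers of $y$ have distinct labels, the other chain leaves $y$ with a strictly larger label. So it comes later in the lexicographic order. Theorem~\ref{t:main-1} is proved. \qed

\section{Consequences}\label{s:consequences}

\subsection{The homotopy type of intervals}

\begin{corollary}\label{c:intervals}
Let $u\leq v$ in $\NC$ with $r=\ell_T(v)-\ell_T(u)\geq2$. The order complex of $(u,v)$ is shellable. It is homotopy equivalent to a wedge of $(r-2)$-spheres indexed by the set
\[
\{z\in[u,v]\mid u\sqsubset z\ll v\}.
\]
In particular, $\NC$ is homotopy Cohen--Macaulay.
\end{corollary}
\begin{proof}
The labels are well ordered, so it remains to list the maximal chains with strictly decreasing labels. In such a chain the labels with sign $+$ come first, and they end at an element $z$ with $u\sqsubset z\ll v$.

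Conversely, let $z$ be such an element. There is exactly one decreasing chain from $u$ to $z$ with signs $+$: add the roots of $\Delta(z)\setminus\Delta(u)$ in decreasing order. By Proposition~\ref{p:descent}, there is exactly one decreasing chain from $z$ to $v$ with signs $-$: remove the roots of $\Delta(z^*)\setminus\Delta(v^*)$ in decreasing order.
\end{proof}

We have $1\sqsubset z$ for all $z$. By Lemma~\ref{l:closure}(1), $z\ll c$ holds if and only if $z$ lies below no $c_J$ with $J\neq\Delta(c)$. Hence Corollary~\ref{c:intro} is the case $u=1$, $v=c$.

\subsection{Interval complexes}
The \emph{interval complex} $K(W,c)$ has one $j$-simplex $[x_1|\cdots|x_j]$ for each sequence of elements $x_i\neq1$ such that $x_1\cdots x_j\in\NC$ and $\ell_T(x_1\cdots x_j)=\sum\ell_T(x_i)$. Its faces are those of the bar construction, and its fundamental group is the dual Artin group, see~\cite{PS}.

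\begin{corollary}
The complex $K(W,c)$ is homotopy equivalent to a CW complex whose $r$-cells are indexed by the pairs $z\ll w$ in $\NC$ with $\ell_T(w)=r$.
\end{corollary}
\begin{proof}
Filter $K(W,c)$ by the reflection length of $x_1\cdots x_j$. Stage $0$ is a point. To pass from stage $r-1$ to stage $r$, one attaches the order complex of $[1,w]$ for each $w\in\NC$ of length $r$. It is attached along the subcomplex of chains which do not contain both $1$ and $w$.

The order complex of $[1,w]$ is contractible, and this subcomplex is the suspension of the order complex of $(1,w)$. By Corollary~\ref{c:intervals}, it is homotopy equivalent to a wedge of $(r-1)$-spheres indexed by the elements $z\ll w$. This is also true for $r=1$. Up to homotopy, we therefore attach one $r$-cell for each such $z$.
\end{proof}

\subsection{Exceptional subcategories of hereditary algebras}

\begin{corollary}
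Let $\Lambda$ be a finite dimensional hereditary algebra over any field, with $n\geq2$ simple modules. The poset of wide subcategories of $\modd\Lambda$ generated by exceptional sequences is EL-shellable. Its proper part is homotopy equivalent to a wedge of $(n-2)$-spheres indexed by the sincere members of the poset.
\end{corollary}
\begin{proof}
By~\cite{HK}, this poset is isomorphic to $\NC(W,c)$, where $W$ is the Weyl group of $\Lambda$ and $c$ is the Coxeter element given by an exceptional ordering of the simple modules. The Serre subcategories correspond to the subwords of $c$. Now apply Theorem~\ref{t:main-1} and Corollary~\ref{c:intro}.
\end{proof}

For a path algebra, the sincere members are in bijection with the basic tilting modules~\cite{IT}. So there is one sphere for each vertex of the tilting graph of $\modd\Lambda$, whatever the representation type.

\end{document}
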